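\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title{Park's exotic four-manifolds and the Barlow surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\mCP}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}

\begin{document}

\begin{abstract}
Ozsv\'ath and Szab\'o proved that Park's two exotic rational surfaces are minimal, and left open whether the larger one is diffeomorphic to the Barlow surface. We prove that it is. We also prove that the smaller one is the rational blow-down of a sphere of square $-4$ in the Barlow surface.
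\end{abstract}

\maketitle

\section{Introduction}

The first exotic $\CP\#8\mCP$ was the Barlow surface \cite{Barlow}, \cite{Kotschick}, a minimal surface of general type constructed from a determinantal quintic with a dihedral symmetry. Park \cite{Park} later applied the rational blow-down of Fintushel and Stern \cite{FS} to rational surfaces. He obtained a symplectic exotic $\CP\#7\mCP$, which we call $P$, and a symplectic exotic $\CP\#8\mCP$, which we call $Q$. Ozsv\'ath and Szab\'o \cite{OS} showed that both are minimal. They also found that Seiberg--Witten invariants do not distinguish $Q$ from the Barlow surface, and left open whether the two are diffeomorphic.

Smaller exotic manifolds have been found since, see for example \cite{AP}. Lee and Park \cite{LP} used other rational blow-downs to construct complex surfaces in both homeomorphism types. On the side of the Barlow surface, Schreyer and Stenger \cite{SS} described an eight-dimensional family of its deformations, and Szab\'o \cite{Szabo} studied Lefschetz pencils on them. These works do not compare the two constructions. Our main result is the following.

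\begin{theorem}\label{thm:Q}
Park's manifold $Q$ is diffeomorphic to the Barlow surface.
\end{theorem}

The other manifold is one further step away.

\begin{theorem}\label{thm:P}
The Barlow surface contains a smoothly embedded sphere of square $-4$ whose rational blow-down is diffeomorphic to $P$.
\end{theorem}

Both statements hold for all choices made in Park's constructions, and they imply the minimality theorems of \cite{OS}. We do not decide whether $P$ is diffeomorphic to the Lee--Park surface with $K^2=2$.

We first degenerate the Barlow surface to a non-normal rational surface. This exhibits it as a rational blow-down of $\CP\#14\mCP$ along two chains. We then trade these chains for Park's chain. The smoothing technique is due to Lee and Park \cite{LP}. The idea of comparing degenerations through flips and partial smoothings comes from Hacking, Tevelev and Urz\'ua \cite{HTU}, \cite{Urzua}.

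\section{Deformation theory}

We recall some facts from \cite[Section 3]{Hacking} and \cite[Chapter 2]{Kollar}. A flat family of semi-log canonical surfaces over a smooth curve is a $\Q$-Gorenstein deformation if its total space has $\Q$-Cartier canonical class. For a projective semi-log canonical surface $X$, the versal space of these deformations is smooth provided that
\begin{equation}\label{eq:obs}
H^2(T_X)=H^1(\cT^1)=H^0(\cT^2)=0,
\end{equation}
where $\cT^i$ are the sheaves governing local $\Q$-Gorenstein deformations. The sheaf $\cT^1$ is supported on the singular locus, and at normal crossing points it is a line bundle on the double curve. The sheaf $\cT^2$ vanishes where the index-one cover is a hypersurface.

\subsection{Rational blow-downs}

Write $[b_1,\dots,b_r]$ for a chain of spheres with squares $-b_i$, and $2^k$ for $k$ entries equal to $2$. Our \emph{Wahl chains} will be $[3,5,2]$ and $\cC_n=[n+2,2^{n-2}]$. Each resolves a singularity $\{xy=z^n\}/\mu_n$ with weights $(1,-1,a)$. The $\Q$-Gorenstein deformations of this singularity are given by $xy=z^n+t$. Passing from the resolution to a fiber with $t\neq0$ is the rational blow-down \cite{FS}, \cite{ParkGen}, \cite{LP}.

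In a complex surface, we allow a member of a chain to be a nodal tree of smooth rational curves. It stands for the sphere obtained by smoothing its nodes. If the surface and such chains vary in a flat family over a connected base, the diffeomorphism type of the rational blow-down is constant. This includes families in which some of the nodes are smoothed.

The next two moves are smooth versions of flips from \cite{HTU}; compare also \cite{Khodorovskiy}.

\begin{lemma}\label{lem:moves}
Let $M$ be an oriented four-manifold.

(a) Let $F\subset M$ be a sphere of square $-n-1$, with $n\geq2$, and let $H$ be a surface meeting $F$ once, transversely and positively. Blow up $n-1$ times along $H$, starting at $H\cap F$. This gives a chain $\cC_n$ beginning with $F$. Its rational blow-down is diffeomorphic to $M$, by a map which is the identity away from a neighborhood of $F$ and takes the proper transform of $H$ to the smoothing of $H\cup F$.

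(b) Suppose $M$ contains a chain $[n+1,2^{n-2}]$, with $n\geq3$. Blow up a general point of its first sphere and rationally blow down the resulting $\cC_n$. The result is diffeomorphic to the rational blow-down of $M$ along the initial subchain $\cC_{n-1}$.
\end{lemma}

\begin{proof}
Put $m=1$ in case (a) and $m=n-1$ in case (b). Let $\C^*$ act on $(x,y,z,w)$ with weights $(1,-1,-m,n)$, and put $t=xy-z^nw^m$. Let $N^-$ and $N^+$ be the quotients of $\{(x,w)\neq0\}$ and $\{(y,z)\neq0\}$. They agree outside the compact curves $\{y=z=0\}$ and $\{x=w=0\}$, which lie over $t=0$. The charts $x=1$ and $y=1$ are smooth over the $t$-line. The other two charts are
$$\{xy=z^n+t\}/\mu_n(1,-1,-m),\qquad \{xy=w^m+t\}/\mu_m(1,-1,n).$$
So the resolutions of the toric surfaces $N_0^\pm$ have the same rational blow-down, compatibly with their identification away from the compact curves.

If $m=1$, then $N_0^+$ is the total space of $\cO(-n-1)$. The compact curve of $N_0^-$ meets the last sphere of $\cC_n$, so the resolution of $N_0^-$ is $[n+2,2^{n-2},1]$. The divisor $w=0$ is a trivial family of disks in $N^-$. In $N^+$ it is the smoothing $xy=t$ of the union of the zero section and a fiber. This proves (a).

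If $m=n-1$, the resolutions are $[c,n+2,2^{n-2}]$ and $[n+1,2^{n-3},c']$, where $c$ and $c'$ come from the compact curves. They resolve the same toric singularity, so $c=1$ and $c'=2$. This proves (b).
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $V$ be a smooth rational surface with $-K_V$ effective. Let $D_0\subset V$ be a nodal curve with rational components, such that the components of non-negative canonical degree are smooth and homologically independent. Form $U$ by repeatedly blowing up nodes of the reduced total transform of $D_0$. Let $D$ be a union of smooth components of this transform, and suppose that a connected component $\Lambda$ of $D$ is a Wahl chain. Let $W$ be the contraction of $\Lambda$.

Then $W$ has a $\Q$-Gorenstein smoothing to which all components of $D-\Lambda$, and all $(-1)$-curves disjoint from $\Lambda$, extend. Suppose moreover that $\Lambda=[3,5,2]$, and that $\Gamma_1,\Gamma_2$ are disjoint $(-1)$-curves meeting $\Lambda$ once each, at opposite ends. Then the image $\Gamma\subset W$ of $\Gamma_1+\Gamma_2$ deforms to a $(-1)$-curve.
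\end{lemma}

\begin{proof}
Let $D_1\subset D_0$ consist of the components of non-negative canonical degree. The residue sequence gives $H^0(\Omega^1_V(\log D_1))=0$. Since $-K_V$ is effective, Serre duality gives $H^2(T_V(-\log D_1))=0$. The normalization of any other component has normal bundle of degree at least $-1$, so $H^2(T_V(-\log D_0))=0$. This vanishing survives blowing up nodes and deleting components. As in \cite[Section 2]{LP}, it follows that $H^2(T_W(-\log(D-\Lambda)))=0$. Thus the local smoothing extends to the pair $(W,D-\Lambda)$. A $(-1)$-curve in the smooth locus extends to any deformation.

The divisor $K_U+\Lambda+\Gamma_1+\Gamma_2$ has degree zero on each component of $\Lambda$. Hence $K_W+\Gamma$ is Cartier, and its degree on $\Gamma$ is $-2$. The two numbers $K_W\cdot\Gamma_i$ are $-2/5$ and $-3/5$, so $\Gamma^2=K_W\cdot\Gamma=-1$. Since $H^2(\cO_W)=0$, the line bundle $\cO(K_W+\Gamma)$ extends to the family. Therefore $\cO(\Gamma)$ extends to a flat sheaf, and Riemann--Roch on a smooth fiber gives $\chi(\cO(\Gamma))=1$. We have $h^2=0$ by duality, and $h^0=1$ because $[1,3,5,2,1]$ is negative definite. So $h^1=0$, and $\Gamma$ deforms. The deformed curve is irreducible because $K_W\cdot\Gamma_i\notin\Z$.
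\end{proof}

\subsection{Curves of genus one}

We will recognize rational surfaces by the following standard argument.

\begin{lemma}\label{lem:adjoint}
Let $V$ be a smooth projective surface with $b_1=0$. Let $N\subset V$ be a rational curve with one node, or a cycle of two smooth rational curves. If $N$ is nef and $N^2=K_V^2+1>0$, then $V$ is rational, and $K_V+N$ is the class of a $(-1)$-curve disjoint from $N$.
\end{lemma}

\begin{proof}
Since $K_V\cdot N<0$, all plurigenera vanish, so $V$ is rational. The restriction $H^0(K_V+N)\to H^0(\omega_N)$ is an isomorphism and $\omega_N$ is trivial. So $K_V+N\sim E$, with $E$ effective and disjoint from $N$. The support of $E$ is negative definite and $K_V\cdot E=-1$, so $E$ contains a $(-1)$-curve $E_0$. The class $E-E_0$ has square zero and is orthogonal to $N$. It vanishes by the Hodge index theorem.
\end{proof}

\section{The Barlow surface}

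We use the description in \cite[Sections 2 and 4]{BBKS}, which is based on \cite{Catanese} and \cite{Barlow}. Put
$$M_s=\begin{pmatrix}
0&x_1&x_2&x_3&x_4\\
x_1&-4x_2&x_3&x_4&0\\
x_2&x_3&sx_4&0&x_1\\
x_3&x_4&0&sx_1&x_2\\
x_4&0&x_1&x_2&-4x_3
\end{pmatrix}.$$
Let $\Phi_s\subset\PP^3$ be the quintic $\det M_s=0$. With $y=(y_0,\dots,y_4)^T$, define $Y_s\subset\PP(1^4,2^5)$ by $M_sy=0$ and $yy^T=\operatorname{adj}M_s$. Its structure sheaf is the sum of $\cO_{\Phi_s}$ and a twist of $\operatorname{coker}M_s$, so this family is flat. The group $\mu_5$ acts with weight $i$ on $x_i$ and weight $-i$ on $y_i$. There are also involutions
$$\tau(x_i,y_i)=(x_{-i},y_{-i}),\qquad \iota(x,y)=(x,-y),$$
with indices modulo $5$. Put $X_s=Y_s/\langle\mu_5,\tau\iota\rangle$. The surface $X_{-4}$ has four nodes, and its minimal resolution is the Barlow surface. For all but finitely many $s$, therefore, $X_s$ has only rational double points. By simultaneous resolution, its minimal resolution is diffeomorphic to the Barlow surface.

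Next we describe a rational blow-down. In $\PP^1\times\PP^1$, let $T_1=\{x=\infty\}$ and $T_2=\{y=\infty\}$. Blow up twice along $T_1$ at $(\infty,0)$, and twice along $T_2$ at $(0,\infty)$. The resulting toric surface $V$ is the union of $\C^2$ and a chain
\begin{equation}\label{eq:six}
(G_1,\ell_1,T_1,T_2,\ell_2,G_2)=[2,1,2,2,1,2].
\end{equation}
Consider pairs of curves $N_i\in|\ell_i-K_V|$ with marked singular points $n_i\in\C^2$. They have arithmetic genus one, and
$$N_i^2=5,\qquad N_1\cdot N_2=6,\qquad N_i\cdot T_j=N_i\cdot G_j=\delta_{ij}.$$
Call the pair \emph{good} if the $N_i$ are nodal, contain no $T_j$ or $G_j$, and meet transversely in six points, and if each $n_i$ is a non-separating node. Blowing up these six points, the $n_i$, and $T_1\cap T_2$ gives two disjoint chains $(T_i,N_i,G_i)=[3,5,2]$ in $\CP\#14\mCP$.

\begin{theorem}\label{thm:Barlow}
For any good pair, the rational blow-down of these two chains is diffeomorphic to the Barlow surface.
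\end{theorem}

On $\C^2$, both linear systems contain all polynomials of bidegree $(1,1)$. So a singularity at a given point imposes three independent conditions, and the space of marked pairs is irreducible. Good pairs form a Zariski open subset, so they all give the same manifold.

We will need one particular good pair. The curves
\begin{equation}\label{eq:example}
\begin{aligned}
F_1&:\ x^2y^2-4xy+2x+2y-1=0,\\
F_2&:\ x^2y^2+xy^2-3x-4y+5=0
\end{aligned}
\end{equation}
lie in $|-K_V|$ and $|\ell_2-K_V|$, and have nodes at $(1,1)$. They are irreducible. Indeed, on $F_1$ we have $4(x-y)^2=(u-1)^2(u^2-6u+1)$ with $u=xy$, and the discriminant of $F_2$ in $y$ is $4(x-1)^2(3x+4)$. Both avoid the torus-fixed points. Move $F_1$ by a general element of the torus. By Kleiman transversality, $(F_1+\ell_1,F_2)$ is then a good pair.

\subsection{The fiber at $s=0$}

Write $(u,v,w)=(y_4,y_0,y_1)$. In the variables $(u,v,w;y_2,y_3)$, the matrix $M_0$ has a zero $2\times2$ diagonal block. The off-diagonal block $B$ and the quadratic form $2q$ of the other diagonal block are given by
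$$B=\begin{pmatrix}x_1&x_2&x_3\\x_2&x_3&x_4\end{pmatrix},\qquad q=x_1vw-2x_2w^2-2x_3u^2+x_4uv.$$
The vector of signed minors
$$m=(x_2x_4-x_3^2,\ x_2x_3-x_1x_4,\ x_1x_3-x_2^2)$$
vanishes on the twisted cubic $x=(1,t,t^2,t^3)$. The quintic $\Phi_0$ is $q(m)=0$, and the $(u,v,w)$ block of $\operatorname{adj}M_0$ is $mm^T$.

Let $S\subset\PP^3\times\PP^2$ be defined by $B(u,v,w)^T=0$ and $q=0$, that is, by
$$\begin{pmatrix}u&v&w&0\\0&u&v&w\\vw&-2w^2&-2u^2&uv\end{pmatrix}x=0.$$
This matrix drops rank at $(0:1:0)$, and at the points $(u:1:w)$ with
$$u^3=-(2uw+1)w^2,\qquad w^3=-(2uw+1)u^2,\qquad uw\neq0.$$
The latter form two free $\mu_5$-orbits, one for each value of $uw$ with $(2uw+1)^2=uw$. By the Porteous formula the degeneracy scheme has length $11$, so it is reduced. Thus $S$ is the blow-up of $\PP^2$ at these eleven points. The hyperplane class of $\PP^3$ pulls back to $H=4L-E$, where $L$ is the class of a line and $E$ is the sum of the exceptional curves.

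The map $S\to\Phi_0$ is an isomorphism away from the twisted cubic. Over the cubic, its fibers are the zeros of the binary form $q|_{\ker B}$. For $t\neq0,\infty$ they are given by
\begin{equation}\label{eq:D}
3t^3u^2+(1+t^5)uw+3t^2w^2=0,\qquad v=-(u+t^2w)/t.
\end{equation}
The binary form never vanishes identically, and it is nondegenerate at $t=0,\infty$. Its discriminant $(1+t^5)^2-36t^5$ has ten simple zeros. So $S$ is the normalization of $\Phi_0$, and the preimage $D\subset S$ of the cubic is a smooth hyperelliptic curve of genus four.

Away from the cubic, $Y_0$ consists of the two disjoint sheets $(u,v,w)=\pm m$. They are preserved by $\tau$ and exchanged by $\iota$. Near a point of the cubic, split off a hyperbolic plane from $M_0$ using a unit entry of $B$, diagonalize the binary form, and complete a square. Up to a nondegenerate summand, $M_0$ becomes
$$\begin{pmatrix}\delta&\beta_2\\ \beta_2&-\beta_1^2\end{pmatrix}.$$
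Here $\beta_1,\beta_2$ generate the ideal of the cubic, and $\delta$ restricts to the discriminant up to a unit. The local equations of $Y_0$ are therefore
$$\eta^2=\delta,\qquad \xi\eta=-\beta_2,\qquad \xi^2+\beta_1^2=0.$$
The first two define a smooth threefold, in which the third defines a normal crossing. The double curve is the connected double cover $\eta^2=\delta$ of the cubic. At a ramification point $\iota$ exchanges the two local branches, so they belong to different sheets. Consequently $Y_0$ is the union of $S$ and $\iota(S)$, meeting transversely along $D$, and $\iota|_D$ is the hyperelliptic involution. Adjunction for the quintic gives $K_S+D=H$. Hence
\begin{equation}\label{eq:numbers}
D=7L-2E,\qquad D^2=5,\qquad K_S\cdot D=1.
\end{equation}

The group $\mu_5$ has four fixed points on $S$, namely the points of $D$ over $t=0,\infty$. Put $Z=S/\mu_5$ and $\Delta=D/\mu_5\cong\PP^1$, and let $j$ be the involution of $\Delta$ induced by $\tau\iota$. Then $X_0$ is obtained from $Z$ by folding $\Delta$ along $j$: its functions are the functions on $Z$ whose restriction to $\Delta$ is $j$-invariant. It is semi-log canonical, and $K_Z+\Delta$ is ample. On total spaces, the maps $Y_s\to\Phi_s$ and $Y_s\to X_s$ are \'etale in codimension one near $s=0$. So $X_s$ is a $\Q$-Gorenstein deformation of $X_0$.

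The minimal resolution $\wt Z$ of $Z$ is a toric surface blown up at two points of the open torus. Use the torus coordinates $(u/v,w/v)$, and multiply the lattice by five, so that it becomes $\{(a,b)\in\Z^2:a+b\equiv0 \bmod 5\}$. The twelve rays are the following seven and their mirror images, which carry the index $2$.
$$\begin{array}{c|ccccccc}
\text{ray}&(5,5)&(3,2)&(4,1)&(5,0)&(1,-1)&(-2,-3)&(-5,-5)\\ \hline
\text{curve}&e_0&T_1&A_1&e_1&B_1&G_1&\\
\text{square}&-1&-3&-2&-1&-3&-2&-1
\end{array}$$
Thus $K_{\wt Z}^2=-2$. The chains contracted in $Z$ are $(T_i,A_i)$ and $(B_i,G_i)$.

By \eqref{eq:D}, the orders of $(u/v,w/v)$ on $D$ are $(1,-1)$ and $(1,4)$ over $t=0$, and $(-1,1)$ and $(4,1)$ over $t=\infty$. Elsewhere on $D$ we have $uw\neq0$. So the proper transform $\wt\Delta$ meets each $A_i$ and $B_i$ once, transversely, and misses all $T_i$, $G_i$ and $e_i$. Since $\iota$ preserves $t$ and $\tau$ exchanges $u$ with $w$, the involution $j$ exchanges $\wt\Delta\cap A_i$ with $\wt\Delta\cap B_i$. Finally,
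$$\wt\Delta^2=\tfrac15D^2-2\cdot\tfrac35-2\cdot\tfrac25=-1.$$

\subsection{A second deformation}

\begin{lemma}\label{lem:second}
There is a $\Q$-Gorenstein deformation of $X_0$ whose general fiber is the contraction of the two chains associated to a good pair.
\end{lemma}

\begin{proof}
Contract $e_0,e_1,e_2,\wt\Delta$ in $\wt Z$. We get a surface $V'$ with $K^2=2$. Let $n_1,n_2,p$ be the images of $e_1,e_2,\wt\Delta$. The curve $N_i=A_i+B_i$ is a cycle with nodes $n_i$ and $p$. It has $A_i^2=0$ and $B_i^2=-1$, so it is nef of square $3$. The curves $N_1$ and $N_2$ meet only at $p$, where the four branches have distinct tangents.

Lemma~\ref{lem:adjoint} gives $(-1)$-curves $\ell_i\sim K_{V'}+N_i$. We compute $\ell_1\cdot\ell_2=0$ and $\ell_i\cdot T_k=\ell_i\cdot G_k=\delta_{ik}$, so $V'$ contains a chain \eqref{eq:six}. After contracting the $\ell_i$ and $G_i$, the curves $T_1,T_2$ have square zero and meet once. Their pencils define a birational morphism to $\PP^1\times\PP^1$. Hence $V'$ is obtained from $V$ by two blow-ups away from \eqref{eq:six}. The centers are distinct, since an exceptional $(-2)$-curve would miss all $N_i,T_i,G_i$ and contradict the ampleness of $K_Z+\Delta$. We obtain a marked pair on $V$, whose curves meet at $p$ and transversely at the two centers.

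Deform this marked pair to good pairs, over a smooth pointed curve. In the product of $V$ with this curve, blow up the sections $T_1\cap T_2$, $n_1$, $n_2$ and the complete intersection $N_1\cap N_2$. This gives a flat family $U_t$ with hypersurface singularities. For $t\neq0$ it is the smooth surface associated to the good pair.

Near $p$, the fiber $U_0$ is $\{\lambda f_1=\mu f_2\}\subset\C^2\times\PP^1$, where $f_i$ is an equation of $N_i$. The quadratic parts of $f_1$ and $f_2$ are coprime. So the normalization is the ordinary blow-up of $p$, and its exceptional curve maps two-to-one onto $\{p\}\times\PP^1$, along which $U_0$ generically has normal crossings. The covering involution exchanges the two tangent directions of each $N_i$, so it equals $j$. A hypersurface satisfies Serre's condition $S_2$. Therefore $U_0$ is $\wt Z$ with $\wt\Delta$ folded along $j$.

We obtain a morphism $\pi:U_0\to X_0$ which contracts the two trees $T_i+A_i+B_i+G_i$ and is an isomorphism elsewhere. The structure sheaves of $U_0$ and $X_0$ are the kernels of the surjections from $\cO_{\wt Z}$ and $\cO_Z$ onto the $j$-anti-invariant part of $\cO_\Delta$. Since $Z$ has rational singularities, it follows that $\pi_*\cO_{U_0}=\cO_{X_0}$ and $R^1\pi_*\cO_{U_0}=0$.

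On the total space, consider the Cartier divisor
$$\mathcal L=5K+\sum_i(3T_i+4N_i+2G_i),$$
formed with proper transforms. On $\wt Z$, the divisors $K$ and $N_i$ pull back to $K_{\wt Z}+\wt\Delta$ and $A_i+B_i$. So $\mathcal L$ has degree zero on the eight contracted curves. Its restriction to $U_0$ therefore descends to $X_0$, and is ample there because its pull-back to $Z$ is $5(K_Z+\Delta)$. Thus $H^1(U_0,k\mathcal L)=0$ for large $k$, and sections extend to the family. They define a contraction onto a flat family $W_t$ with $W_0=X_0$.

For $t\ne0$ this contracts the two chains. For small $t$ it contracts nothing else. Indeed, a contracted curve specializes to an effective combination of the eight curves, and $\sum(T_i+N_i+G_i)$ has negative degree on each of these. Finally, $\mathcal L$ descends to five times the canonical class of the new total space, so this class is $\Q$-Cartier.
\end{proof}

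\begin{lemma}\label{lem:unobstructed}
The versal $\Q$-Gorenstein deformation space of $X_0$ is smooth.
\end{lemma}

\begin{proof}
We check \eqref{eq:obs}. Outside two points, $X_0$ agrees with $U_0$ and is locally a hypersurface. At these two points its index-one cover is $Y_0$, which has normal crossings. So $\cT^2=0$.

The sheaf $\cT^1$ is supported on $\Delta/j\cong\PP^1$. On $Y_0$ we have $\partial_s\det M_s=x_4y_2^2+x_1y_3^2$. At a general point of $D$ we have $(y_2:y_3)=(t:-1)$, and this derivative is a nonzero multiple of $1+t^5$. So the family $X_s$ gives a section which generates $\cT^1$ outside a finite set. Hence $H^1(\cT^1)=0$.

By duality, it remains to show that any $\varphi:T_{X_0}\to\omega_{X_0}$ vanishes. At a normal crossing point $\{ab=0\}\subset\C^3_{a,b,z}$, the tangent sheaf is generated by $a\partial_a$, $b\partial_b$, $\partial_z$. The section $\varphi(a\partial_a)$ is killed by $b$, so it is divisible by $a$, and symmetrically. Thus $\varphi$ pulls back to a $\mu_5$-invariant section of $\Omega^1_S(K_S+D)$. Its restriction to $D$ is an invariant quadratic differential. This descends to a quadratic differential $\rho$ on $\Delta$, with at most simple poles at the four branch points.

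A section of $\omega_{X_0}$ has opposite residues on the two branches, so $j^*\rho=-\rho$. On the other hand, choose a coordinate with $j(z)=-z$ and branch points $\pm z_1,\pm z_2$. Then $\rho$ is a multiple of $dz^2/((z^2-z_1^2)(z^2-z_2^2))$, which is $j$-invariant. So $\rho=0$, and $\varphi$ is a section of $\Omega_S^1(\log D)\otimes K_S$.

Its residue is a section of $K_S|_D$, which has degree one by \eqref{eq:numbers}. As $D$ is not rational, a nonzero section would be unique up to scale. Its zero would be fixed by both $\mu_5$ and $\tau$, and $D$ has no such point. Therefore $\varphi\in H^0(\Omega^1_S\otimes K_S)$, which vanishes because $S$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Barlow}]
In the smooth versal space of $X_0$, the fibers with at most rational double points form the complement of a proper analytic subset. This locus is connected and contains the $X_s$ for small $s\neq0$. So the minimal resolutions of all these fibers are diffeomorphic to the Barlow surface. The surfaces $W_t$ of Lemma~\ref{lem:second} lie in its closure. A fiber in this locus close to $W_t$ is a $\Q$-Gorenstein smoothing of both singular points, so it is the required rational blow-down.
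\end{proof}

\section{The four-manifold $Q$}

Park starts with a rational elliptic surface with an $\wt E_6$ fiber and four nodal fibers. He takes the union of a section $\sigma$ and three nodal fibers, and blows up their three nodes. This gives a sphere of square $-7$, which three components $R_1,R_2,R_3$ of the $\wt E_6$ fiber extend to $\cC_5=[7,2,2,2]$. The rational blow-down is $Q$.

More generally, an \emph{admissible configuration} consists of the following data.
\begin{itemize}
\item A smooth rational surface $Z$ with $K_Z^2=0$ and $-K_Z$ nef.
\item A chain of smooth rational curves $(\sigma,R_1,R_2,R_3)=[1,2,2,2]$.
\item A nodal curve $C\in|\sigma-3K_Z|$ containing no $R_i$, all of whose components but one are homologous to multiples of $K_Z$.
\item Three nodes of $C$ whose blow-up turns $C$ into a tree $R_0$ of smooth rational curves.
\end{itemize}
Then $(R_0,\dots,R_3)=\cC_5$. Park's configuration is admissible, so Theorem~\ref{thm:Q} is a special case of the next statement.

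\begin{theorem}\label{thm:adm}
The rational blow-down of any admissible configuration is diffeomorphic to the Barlow surface.
\end{theorem}

The proof uses two uniqueness lemmas.

\begin{lemma}\label{lem:adm}
All admissible configurations have diffeomorphic rational blow-downs.
\end{lemma}

\begin{proof}
We first make the configuration general. Contract $\sigma$ to a point $p$ of a weak del Pezzo surface $S$ of degree one. The image of $R_1$ is a $(-1)$-curve $\ell$ through $p$. Since $H^2(T_S(-\log D))=0$ for the union $D$ of all $(-2)$-curves, we can deform $S$ so that only the $(-2)$-curves $R_2,R_3$ survive \cite{BW}. The curve $\ell$ persists, and we move $p$ to a very general point of it.

The unramified map $R_0\to Z$ follows this deformation. Indeed, $H^1$ of its normal bundle is dual to $H^0$ of the pull-back of $K_Z$. This pull-back has degree $-1$ on one component and degree zero on the others, so it has no sections. The deformed image is still nodal.

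Let $o$ be the base point of $|-K_S|$. The class $\ell+K_S$ has square $-2$, while its projection to the span of $R_2,R_3$ has square $-2/3$. So $\ell$ gives a section of infinite order of the elliptic surface $\mathrm{Bl}_oS$. Hence the anticanonical curve $E$ through $p$ is smooth, and $p-o$ has infinite order on it. It follows that no rational curve in $Z$ is homologous to a multiple of $K_Z$, so $C$ is now irreducible. Its image in $S$, also written $C$, lies in $|-3K_S|$ and is double at $p$. It cuts $2p+p'\sim3o$ on $E$, so it avoids $o$.

We now parametrize such data. The anticanonical model of $S$ is a sextic in $\PP(1,1,2,3)$, with coordinates $t_0,t_1,x,y$ and an $A_2$ point on $\ell$. Choose coordinates such that
$$C=\{y=0\},\qquad \ell=\{x=0,\ y=h(t_0,t_1)\},$$
with $p$ over $t_0=0$ and the singular point over $t_1=0$. The sextic is
\begin{equation}\label{eq:sextic}
(y-h)(y-h')+lxy+x^3+a_2x^2+a_4x=0,
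\end{equation}
where $l,a_2,h',a_4$ are binary forms of degrees $1,2,3,4$. Put $a_6=hh'$.

On the normalization $\PP^1$ of $C$, let the quadratic form $q$ cut out the preimage of $p$, and let $qm$ cut out the preimage of $\ell$. Then
$$t_0=qm_0,\qquad x=qmr,$$
where $m_0,m$ are linear, and $r,t_1$ are cubic forms. Let $\mathcal P$ be the open set of tuples $(q,m_0,m,r,t_1)$ for which $t_1$ is coprime to $t_0$ and $x$. A point of $\mathcal P$ determines $a_2,a_4,a_6$, as the coefficients of the characteristic polynomial of $x$ for the triple cover $(t_0:t_1)$. It also determines $h$ up to scale, as the norm of $qm$, and this norm divides $a_6$.

Set $t_0=1$, $t=t_1$, $\eta=y-h$ and $h_0=h(0)$. We have $h_0\neq0$, since $C$ avoids the singular point. Equation \eqref{eq:sextic} becomes
$$\eta^2+(h-h')\eta+lx\eta+(lh+a_4)x+a_2x^2+x^3=0.$$
It is singular at the origin exactly when $h_0^2=a_6(0)$ and $l(0)=-a_4(0)/h_0$. In particular our tuple lies in $\mathcal P$. The quadratic part at the origin is then
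$$\eta^2+l(0)x\eta+a_2(0)x^2+t(\alpha\eta+\beta x),$$
where $\alpha$ and $\beta$ are the derivatives of $h-h'$ and $lh+a_4$ at $0$. It is degenerate exactly when $\beta=\lambda\alpha$ for a root $\lambda$ of $\lambda^2-l(0)\lambda+a_2(0)$. This relation determines the remaining coefficient of $l$. So all our data come from the degree four cover $\mathcal H\to\mathcal P$ defined by
$$h_0^2=a_6(0),\qquad h_0\lambda^2+a_4(0)\lambda+h_0a_2(0)=0.$$

We claim that $\mathcal H$ is irreducible. Fix general $q,m_0,m,t_1$. The values $x_1,x_2,x_3$ of $x/t_0^2$ at the roots of $t_1$ are independent linear functions of $r$. We have $a_6(0)=-x_1x_2x_3$, so a loop around $x_1=0$ changes the sign of $h_0$. The discriminant of the equation for $\lambda$ is
$$(x_1x_2x_3)^2\Big(\sum_i x_i^{-2}-2\sum_{i<k}x_i^{-1}x_k^{-1}\Big).$$
The second factor is a nondegenerate quadratic form in the $x_i^{-1}$. A small loop around its zero set fixes $h_0$ and exchanges the two values of $\lambda$. So the monodromy is transitive, which proves the claim.

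Consider the points of $\mathcal H$ for which the sextic has a single singularity, of type $A_2$, and $C$ is irreducible, has multiplicity two at $p$, and has nodal proper transform in $Z$. They form a Zariski open, hence connected, family of admissible configurations. We have deformed every admissible configuration into this family.
\end{proof}

An \emph{intermediate configuration} is a smooth projective surface $U$ with $b_1=0$ and $K_U^2=-5$, containing disjoint chains of smooth rational curves
$$(b,F_2,g)=[3,5,2],\qquad (F_1,y_1,y_2)=[6,2,2],$$
and seven disjoint $(-1)$-curves $n_1,n_2,\sigma_1,\dots,\sigma_4,z$. These are required to meet the chains transversely, and only as follows. The curve $n_i$ meets $F_i$ twice. Each $\sigma_k$ meets $F_1$ and $F_2$ once. The curve $z$ meets $F_1$ and $b$ once, and meets $g$ at most once.

\begin{lemma}\label{lem:int}
All intermediate configurations have diffeomorphic rational blow-downs along their two chains.
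\end{lemma}

\begin{proof}
Contract the seven curves. On the resulting surface $\Sigma$, the $F_i$ are one-nodal rational curves, and
$$K^2=2,\qquad F_i^2=3,\qquad F_1\cdot F_2=4,\qquad b^2=-2.$$
Lemma~\ref{lem:adjoint} gives $(-1)$-curves $\epsilon_i\sim K+F_i$. They are disjoint, and $\epsilon_i\cdot b=\epsilon_2\cdot F_1=1$.

Suppose $z$ meets $g$. Then $\epsilon_2$ is disjoint from $g,F_2,y_1,y_2$, and misses the node of $F_1$. It therefore avoids all seven image points. We may use it in place of $z$, and so we assume that $z$ misses $g$.

Now $(b,\epsilon_1,y_1,y_2)$ and $(b,\epsilon_2,g)$ are chains, meeting only in $b$. Contract $\epsilon_1,y_1,y_2$ and $\epsilon_2,g$. We get a surface with $K^2=7$, on which $-K\sim F_1$ is nef and $b$ is a smooth rational curve of square $3$. The system $|b|$ maps it birationally onto a cubic surface in $\PP^4$. There is no curve of square less than $-2$, so the image is the smooth scroll $\mathbb F_1$.

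Regard $\mathbb F_1$ as the plane blown up at a point, with exceptional curve $E$, and $b$ as a fixed conic through that point. Let $V'$ be its blow-up along $b$, three times at a point $q_1$ and twice at a point $q_2$. We have shown that $\Sigma$ is the blow-up of such a $V'$ at one point $k$. On $V'$ we have $F_i\in|\epsilon_i-K_{V'}|$ and $F_1\cdot F_2=5$, and both curves pass smoothly through $k$. Their nodes lie over $\mathbb F_1\setminus(b\cup E)$, since they meet each component of the total transform of $b\cup E$ at most once.

Take as parameters the points $q_i$ and the curves $F_i$, each with a marked singular point in $\mathbb F_1\setminus(b\cup E)$. The two linear systems have constant dimension, since $H^0(-K_{\mathbb F_1})$ surjects onto $H^0(b,\cO(5))$. They contain the union of $b$ with any line, so a marked singularity imposes three independent conditions. The parameter space is therefore irreducible.

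The parameters determine $U$ and its chains. Indeed, either $F_1$ and $F_2$ meet in five distinct points, all of which are blown up, or $k$ is their unique point of tangency. The scheme $F_1\cap F_2$ is finite and flat over nearby parameters. So $k$, and with it the whole configuration, follows any small change of parameters after a finite base change. The parameters which occur thus form an open constructible set, on which the diffeomorphism type is locally constant. Such a set is Zariski open, hence connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adm}]
We first pass from a good pair to an intermediate configuration. Take the pair $(F_1+\ell_1,F_2)$ from \eqref{eq:example}. After the nine blow-ups, $F_1^2=-5$ and $\ell_1^2=-2$. Apply Lemma~\ref{lem:moves}(a) with $n=4$, $F=F_1$ and $H=\ell_1$. Without changing the total rational blow-down, we get a surface with $K^2=-8$ and three chains
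$$(T_1,\ell_1,G_1)=[3,5,2],\quad (T_2,F_2,G_2)=[3,5,2],\quad (F_1,y_1,y_2)=\cC_4.$$
Apply Lemma~\ref{lem:smooth} to the first chain, starting from the curve $F_1+F_2+\ell_1+\sum(T_i+G_i)$ on $V$. The smooth fiber has $K^2=-5$ and contains the other two chains. The curve $\ell_2$ persists, as do the exceptional curves over the nodes of the $F_i$ and over $F_1\cap F_2$. This is an intermediate configuration, with $b=T_2$, $g=G_2$ and $z=\ell_2$. By Theorem~\ref{thm:Barlow} and Lemma~\ref{lem:int}, every intermediate configuration gives the Barlow surface.

By Lemma~\ref{lem:adm}, it remains to find one manifold $M$ which comes from both an intermediate and an admissible configuration. Take a rational elliptic surface with an $I_4$ fiber $R_1+\dots+R_4$ and eight nodal fibers \cite{Persson}, and a section $a$ meeting $R_1$. Contract $a,R_1,R_2,R_3$, and let $e_1,\dots,e_4$ be the total exceptional classes. The result is a del Pezzo surface of degree four. The image point is the node of the anticanonical curve $R_4$, so it lies on no $(-1)$-curve. Write this surface as a blow-up of the plane, with line class $L$ and exceptional curves $\sigma_0,\dots,\sigma_4$. The class
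$$b=2L-\sigma_0-e_1-\dots-e_4$$
has square $-1$, degree zero on $R_1,R_2,R_3$, and degree one on $R_4$. It is therefore a section, and $a\cdot b=1$. The sections $\sigma_1,\dots,\sigma_4$ are disjoint from one another and from $a,b,R_1,R_2,R_3$.

Choose nodal fibers $F_1,F_2$ which miss $a\cap b$. Blow up their nodes, the point $a\cap b$ and the point $b\cap F_1$, with exceptional curves $n_1,n_2,u,z$. Then blow up twice along $a$ at $a\cap F_2$, getting a $(-2)$-curve $g$ and a $(-1)$-curve $x$. The resulting surface $U$ has $K^2=-6$, with $a^2=-4$ and $F_1^2=-5$. It contains disjoint chains
$$(b,F_2,g)=[3,5,2],\qquad (a+F_1,R_1,R_2,R_3)=\cC_5.$$
Let $M$ be the rational blow-down of both. Lemma~\ref{lem:smooth} is available here: start from the contraction of $\sigma_1,\dots,\sigma_4$ in the elliptic surface, with $D_0=F_1+F_2+a+b+R_1+R_2+R_3$.

On the one hand, apply Lemma~\ref{lem:moves}(a) with $n=4$, $F=F_1$ and $H=a$, and then smooth the chain $(a,R_1,R_2,R_3)$. The smooth fiber has $K^2=-5$, and the curves $n_1,n_2,\sigma_1,\dots,\sigma_4,z$ persist. So $M$ comes from an intermediate configuration.

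On the other hand, smooth the chain $(b,F_2,g)$ in $U$, keeping $a$, $F_1$ and $R_1,R_2,R_3$. By Lemma~\ref{lem:smooth}, the curves $u+x$ and $z+x$ deform to $(-1)$-curves $u'$ and $z'$. They are disjoint, since on the singular fiber
$$(u+x)\cdot(z+x)=(u+x)^2+(u+x)\cdot(z-u)=-1+1=0.$$
The curve $u'$ meets $a$ twice, and $z'$ meets $a$ and $F_1$ once each. Contract $n_1,u',z'$. We get a surface $Z$ with $K_Z^2=0$, on which $a$ and $F_1$ are one-nodal rational curves with
$$a^2=1,\qquad F_1^2=0,\qquad a\cdot F_1=2.$$
By Lemma~\ref{lem:adjoint}, $Z$ is rational and $\sigma\sim K_Z+a$ is a $(-1)$-curve. It forms a chain with $R_1,R_2,R_3$. The class $F_1+2K_Z$ has square zero and is orthogonal to $a$, so it vanishes. Hence $-K_Z$ is nef and $a+F_1\sim\sigma-3K_Z$. This is an admissible configuration with rational blow-down $M$.
\end{proof}

\section{The four-manifold $P$}

To construct $P$, Park uses the section and all four nodal fibers of the same elliptic surface. After four blow-ups this gives a sphere of square $-9$. Five components $R_1,\dots,R_5$ of the $\wt E_6$ fiber extend it to $\cC_7$, and $P$ is the rational blow-down. We first change the elliptic surface.

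\begin{lemma}\label{lem:I2}
The manifold $P$ arises in the same way from a rational elliptic surface with $R_1,\dots,R_5$ in an $I_6$ fiber, using a section $\sigma$, three nodal fibers $F_1,F_2,F_3$, and an $I_2$ fiber $A+B$, with one node of each of these four fibers blown up.
\end{lemma}

\begin{proof}
Consider the pencils
$$xy(x+y+\alpha z)+z^2(\beta x+\gamma y)=\lambda z(z^2+\varepsilon xy),$$
with $\varepsilon\beta,\varepsilon\gamma\neq1$. There are three infinitely near base points at each of $(1:0:0)$ and $(0:1:0)$. The four resulting $(-2)$-curves and the line $z=0$ form a chain $R_1,\dots,R_5$ in the fiber $\lambda=\infty$. The last exceptional curve over $(1:0:0)$ is a section $\sigma$ meeting $R_1$. This fiber has type $\wt E_6$ for $\varepsilon=0$ and type $I_6$ in general.

Put $z=1$, $u=xy$ and $w=x(u+\beta)-y(u+\gamma)$. The fibers become
$$w^2=\big(\lambda(1+\varepsilon u)-\alpha u\big)^2-4u(u+\beta)(u+\gamma).$$
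For $\varepsilon=0$ this is the general Weierstrass form with an $\wt E_6$ fiber at infinity. Translations act transitively on sections, and inversion exchanges the two legs not met by the zero section. So Park's configuration occurs at $\varepsilon=0$, whatever the choices.

For general parameters, the six nodal fibers correspond to the six tangent lines from the point $O=(-1:\alpha:\varepsilon)$ to the cubic $v^2=4u(u+\beta)(u+\gamma)$. Choosing four of them amounts to choosing the other two, and two general tangent lines determine $O$. So the space of general pencils with four chosen nodal fibers is irreducible. Park's four nodes persist for small $\varepsilon$, so all these choices give $P$.

Now take general parameters with $\beta=\gamma$. The cubic is nodal, and has four ordinary tangent lines through $O$. The line through its node gives a fiber $(xy+\beta)(x+y+\kappa)=0$ for some constant $\kappa$, of type $I_2$. Choose one node of this fiber and three of the nodal fibers. The four chosen critical points are nondegenerate, so they persist to nearby general parameters. Hence this configuration also gives $P$.
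\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
In Lemma~\ref{lem:I2}, let $A$ be the component meeting $\sigma$. After the four blow-ups, $B$ has square $-3$ and meets the rest of the configuration at one point of $A$. Blow up this point. By Lemma~\ref{lem:moves}(a) with $n=2$, the manifold $P$ is the rational blow-down of the two disjoint chains
$$B=[4],\qquad (\sigma+F_1+F_2+F_3+A,\ R_1,\dots,R_5)=\cC_7.$$
Let $M$ be the rational blow-down of the second chain alone. It contains $B$, and we must identify it with the Barlow surface.

The two exceptional curves over $A\cap B$ each meet $\cC_7$ once, in its first sphere. Apply Lemma~\ref{lem:moves}(b) with $n=7$ and then with $n=6$. This shows that $M$ is the rational blow-down of
$$(\sigma+F_1+F_2+F_3+A,\ R_1,R_2,R_3)=\cC_5$$
in the elliptic surface blown up only at the nodes of the $F_i$. Here $A$ has square $-2$ and meets the other curves only at one point of $\sigma$. A Dehn twist along $A$ takes the smoothing of $\sigma+A$ to $\sigma$. So we may omit $A$. What remains is an admissible configuration, and Theorem~\ref{thm:adm} applies.
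\end{proof}

Finally, we recover the results of \cite{OS}. The Barlow surface is minimal of general type, so its small-perturbation basic classes are $\pm K$. The same then holds for $Q$. By Theorem~\ref{thm:P} and the rational blow-down formula \cite{FS}, $P$ has at most two basic classes. Its canonical class and the negative of that class are basic \cite{Park}, so there are no others. The blow-up formula then shows that $P$ and $Q$ are minimal.

\begin{thebibliography}{99}

\bibitem{AP} A. Akhmedov and B. D. Park, \emph{Exotic smooth structures on small 4-manifolds with odd signatures}, Invent. Math. 181 (2010).

\bibitem{Barlow} R. Barlow, \emph{A simply connected surface of general type with $p_g=0$}, Invent. Math. 79 (1985).

\bibitem{BBKS} C. B\"ohning, H.-C. Graf von Bothmer, L. Katzarkov and P. Sosna, \emph{Determinantal Barlow surfaces and phantom categories}, J. Eur. Math. Soc. 17 (2015).

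\bibitem{BW} D. Burns and J. Wahl, \emph{Local contributions to global deformations of surfaces}, Invent. Math. 26 (1974).

\bibitem{Catanese} F. Catanese, \emph{Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications}, Invent. Math. 63 (1981).

\bibitem{FS} R. Fintushel and R. Stern, \emph{Rational blowdowns of smooth 4-manifolds}, J. Differential Geom. 46 (1997).

\bibitem{Hacking} P. Hacking, \emph{Compact moduli of plane curves}, Duke Math. J. 124 (2004).

\bibitem{HTU} P. Hacking, J. Tevelev and G. Urz\'ua, \emph{Flipping surfaces}, J. Algebraic Geom. 26 (2017).

\bibitem{Khodorovskiy} T. Khodorovskiy, \emph{Smooth embeddings of rational homology balls}, Topology Appl. 161 (2014).

\bibitem{Kollar} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem{Kotschick} D. Kotschick, \emph{On manifolds homeomorphic to $\CP\#8\mCP$}, Invent. Math. 95 (1989).

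\bibitem{LP} Y. Lee and J. Park, \emph{A simply connected surface of general type with $p_g=0$ and $K^2=2$}, Invent. Math. 170 (2007).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{On Park's exotic smooth four-manifolds}, arXiv:math/0411218.

\bibitem{ParkGen} J. Park, \emph{Seiberg--Witten invariants of generalised rational blow-downs}, Bull. Austral. Math. Soc. 56 (1997).

\bibitem{Park} J. Park, \emph{Simply connected symplectic 4-manifolds with $b_2^+=1$ and $c_1^2=2$}, Invent. Math. 159 (2005).

\bibitem{Persson} U. Persson, \emph{Configurations of Kodaira fibers on rational elliptic surfaces}, Math. Z. 205 (1990).

\bibitem{SS} F.-O. Schreyer and I. Stenger, \emph{An 8-dimensional family of simply connected Godeaux surfaces}, arXiv:2009.05357.

\bibitem{Szabo} Z. Szab\'o, \emph{Three minimal surfaces with $p_g=0$ and $(K^2,|\pi_1|)=(8,875),(6,1),(5,1)$}, arXiv:2612.39521.

\bibitem{Urzua} G. Urz\'ua, \emph{Identifying neighbors of stable surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016).

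\end{thebibliography}

\end{document}
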